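\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\1}{\mathbf 1}
\newcommand{\Q}{\mathcal Q}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pg}{p_{\rm guess}}
\newcommand{\Acc}{\operatorname{Acc}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\Pl}{\mathsf P}
\newcommand{\On}{\mathsf O}

\title{Interactive Proofs with Correlated Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard interactive proofs can be broken by a source that makes a single
challenge predictable. We show that $\IP=\PSPACE$ nevertheless requires nothing
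of the verifier's randomness except min-entropy. For every language in $\PSPACE$
and every tape length $N$, we give a public-coin protocol with perfect
completeness in which a cheating prover succeeds with probability at most
$N^{\poly(n)}$ times its probability of guessing the entire tape. Min-entropy
$N^\gamma$ therefore suffices for every $\gamma>0$, all but $N^\gamma$ bits of a
uniform tape may leak in advance, and error $2^{-k}$ costs $k+\poly(n)\log k$
uniform coins. Uniform $\mathsf{NC}$ has doubly efficient proofs of the same kind.
The earlier simulation of interactive proofs required fresh entropy in every
block of the tape.

In contrast to the corresponding theorem for algorithms, this one has no
black-box proof. The entropy rate needed for a polynomial-time black-box
simulation of $g$-round protocols is $2^{-\Theta(\log^2n/g)}$, and the lower bound
allows private coins and additional rounds. At any constant rate below one, such
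a simulation exists exactly when $g=O(\log^2n)$. Relative to an oracle,
interactive proofs lose power even when every prefix of the tape has entropy rate
$0.99$.
\end{abstract}

\section{Introduction}

What must a verifier assume about its coins in order to catch a lying prover? For
a randomized algorithm running alone, the analogous question has a complete
answer. Polynomial-time simulations were found first for semi-random sources
\cite{VV}, then for sources with fresh entropy in every block \cite{CG}, and
finally for sources that guarantee only a total amount of min-entropy
\cite{Z96,SSZ,ACRT}. For interactive proofs, Dodis, Ong, Prabhakaran, and Sahai
\cite{DOPS} reached the second stage. To our knowledge, the third has been open
for protocols with polynomially many rounds, even at entropy rate $0.99$. This
paper settles it.

\paragraph{The source model.}
On inputs of length $n$, the verifier has one tape $\omega\in\{0,1\}^N$ and no other
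randomness. The law $\nu$ of the tape is chosen adversarially, together with the
prover. We assume only that no tape has probability above $2^{-k}$. This includes
the prefix-bounded sources recently studied by Xu \cite{Xu}, in which each word
$w$ begins the tape with probability at most $D2^{-s|w|}$. Such a source can
accumulate entropy for a while and then dictate a stretch of the tape. Xu
determines what this does to scheduling, local search, and noisy search. We ask
what it does to proof systems.

\paragraph{Why interaction is different.}
In the sum-check protocol \cite{LFKN}, a prover who knows one challenge in advance
can exchange a false claim for a true one and then play honestly. Sequential
repetition does not help. With $g$ challenges per repetition, a source that fixes
the last challenge of each still has rate at least $1-1/g$ on every prefix. The
usual remedy for algorithms is to apply an extractor to the whole tape and try
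all seeds. Here the copies would talk to the same prover, and the messages of one
copy could disclose the future challenges of another.

\paragraph{Approach.}
Our verifier never withdraws a question. It keeps every claim that the prover has
made, and it challenges each of them again after every new bit, using \emph{the
entire prefix read so far} as the challenge. Interpolating curves merge the claims,
so their number stays polynomial. A false claim withstands a challenge only if the
current prefix is a root of a fixed nonzero polynomial of low degree. The source
can thus delay the verifier only by staying inside a small subtree of prefixes.

\paragraph{What is technically new.}
Arithmetization, curves, and samplers are standard. There are three new
ingredients. The first is the protocol just described, together with a reduction
that turns a cheating prover into a predictor for the whole tape. The second is a
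polynomial-size family of timetables, one of which finds entropy in each of
$\log^2n$ successive intervals wherever the source has placed it
(Lemma~\ref{lem:schedules}). The third is an attack on arbitrary black-box
verifiers, which predicts their messages in random windows of all lengths at once
(Appendix~\ref{app:lower}).

\paragraph{$\IP=\PSPACE$ from min-entropy alone.}
The soundness error of our protocol is at most $N^{\poly(n)}$ times the probability
that the prover could have guessed the tape before the interaction
(Theorem~\ref{thm:main}). In particular, a deterministic prover can have a false
statement accepted on at most $N^{\poly(n)}$ of the $2^N$ tapes. The polynomial in
the exponent does not depend on $N$. The verifier reads the tape once, in order,
and publishes each bit as it reads it.

\paragraph{A sharp rate for black-box simulation.}
The protocol uses the algebraic structure of $\PSPACE$, and some such structure is
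necessary. A polynomial-time simulation that treats a $g$-round protocol as a black
box can work at entropy rate $2^{-O(\log^2n/g)}$ and no lower
(Theorems~\ref{thm:upper} and~\ref{thm:lower}). Block sources suffice relative to
every oracle, whereas prefix-bounded sources do not
(Corollary~\ref{cor:oracle}). The distinction between per-block and cumulative
guarantees, which motivates \cite{Xu}, therefore separates relativized complexity
classes.

\paragraph{Related work.}
Soundness against weak sources is a form of randomness-efficient error reduction.
Bellare, Goldreich, and Goldwasser \cite{BGG} reduce the error of a public-coin
protocol with $g$ rounds and $\ell$ coins per round to $2^{-k}$ using
$O(g(\ell+k))$ coins. For $\PSPACE$, we bring the coefficient of $k$ down from
$O(g)$ to one. For black-box methods, we show that $\Omega(kg/\log^2n)$ coins are
necessary.

\paragraph{Organization.}
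Section~\ref{sec:model} fixes the definitions. Sections~\ref{sec:pspace}
and~\ref{sec:blackbox} state and explain the results, and
Section~\ref{sec:conclusion} lists open questions. Appendix~\ref{app:related}
credits the tools we use, and the remaining appendices contain the proofs.

\section{Weak sources and soundness}\label{sec:model}

\paragraph{Tapes and sources.}
We write $\log$ for the base-two logarithm. A \emph{source} is a law $\nu$ on
$\{0,1\}^N$. It has \emph{min-entropy $k$} if every tape has probability at most
$2^{-k}$, and \emph{rate $s$} if it has min-entropy $sN$. Let $\nu[w]$ be the
probability that the tape starts with $w$. Following \cite{Xu}, with fair bits as
the reference law, put
\[
 \Q_{s,D}=\{\nu:\ \nu[w]\le D2^{-s|w|}\text{ for all }w\}.
\]
A \emph{cover} of $E\subseteq\{0,1\}^N$ is a set of words containing a prefix of each
member of $E$. We use the tree max-flow/min-cut identity in the form
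\cite[Theorem~2.1]{Xu}:
\begin{equation}\label{eq:capacity}
 \max_{\nu\in\Q_{s,1}}\nu(E)=\min_{\mathcal B\text{ covers }E}\ \sum_{w\in\mathcal B}2^{-s|w|}
 \qquad(0<s\le1).
\end{equation}

\paragraph{Provers and side information.}
Provers are computationally unbounded. A protocol \emph{tolerates} a class of sources
if it has completeness at least $2/3$ and soundness error at most $1/3$ under each of
them. In the main theorem, the prover may also start with side information $Z$,
classical or quantum, that is correlated with the tape. We write $\pg(\omega\mid Z)$
for the largest probability with which a procedure given $Z$ outputs $\omega$. Without
side information, this is $\max_\omega\nu(\omega)$.

\paragraph{Games and black-box verifiers.}
A \emph{$g$-round game} is a set $G\subseteq(Y\times A)^g$ of winning plays
$(y_1,a_1,\dots,y_g,a_g)$. Each of $Y$ and $A$ consists of all bit strings of some
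length. In round $i$, Merlin chooses $y_i$ and then Arthur draws $a_i$ uniformly. The
\emph{value} of a partial play is Merlin's optimal winning probability from it, and the
value of the game is that of the empty play.

A \emph{black-box verifier} has membership queries to $G$. With the help of a prover, it
must accept games of value one and reject games of value at most $1/3$. It has
\emph{cost $C$} if its tape has length $N\le C$, it makes at most $C$ queries, and the
interaction has $C$ rounds, each consisting of a bit from the verifier and then a bit
from the prover. Its tape may be private, it may query at any time, and its computation
is unrestricted. After padding with dummy bits, every polynomial-time oracle verifier
has polynomial cost.

\section{Polynomial space: soundness from unpredictability alone}\label{sec:pspace}

We state the theorem for alternating machines with random access to the input. This
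covers both $\PSPACE$ and $\mathsf{NC}$. Resource bounds are assumed constructible.

\begin{theorem}[Cheating requires guessing the tape]\label{thm:main}
Let $L$ be decided by an alternating Turing machine in time $R$ and space
$S\ge\log n$. There is a public-coin protocol that, given an input $x\in\{0,1\}^n$ and
a tape of any length $N\ge2$, has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item If $x\in L$, the honest prover is accepted on every tape.
\item If $x\notin L$, then for every source and every prover with side information $Z$,
\[
 \Pr\{\text{accept}\}\le (NS)^{O(RS)}\,\pg(\omega\mid Z).
\]
\item The communication is $\poly(R,S,N)$, the verifier takes time
$n\poly(R,S,N)$, and the honest prover takes time $2^{O(S)}\poly(R,N)$.
\end{enumerate}
\end{theorem}

\begin{corollary}[$\IP=\PSPACE$ with any weak source]\label{cor:pspace}
For every $L\in\PSPACE$ there are a polynomial $r=r(n)$ and a public-coin protocol with
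verifier time $\poly(n,N)$, perfect completeness, and soundness error at most
$N^r\pg(\omega\mid Z)$. In particular:
\begin{enumerate}[label=(\roman*),nosep]
\item For every $\gamma>0$, some $N=\poly(n)$ gives error $2^{-n}$ under every source of
min-entropy $N^\gamma$. The same holds for a uniform tape about which the prover has
received $N-N^\gamma$ arbitrary bits of information.
\item Over $\Q_{s,D}$, error $\eta$ is achieved with
$N=O\bigl(s^{-1}(r\log(2r/s)+\log(D/\eta))\bigr)$.
\item With uniform coins, error $2^{-k}$ is achieved with $N=k+O(r\log(k+r))$.
\end{enumerate}
If $L$ is in logspace-uniform $\mathsf{NC}$, then $r$ is polylogarithmic. For every
$\gamma>0$, min-entropy $N^\gamma$ is then tolerated with polylogarithmic $N$, verifier
time $n\poly(\log n)$, and a polynomial-time honest prover.
\end{corollary}

\paragraph{Ladders and claims.}
A \emph{ladder} of height $T$ and degree $\Delta\ge1$ is a sequence of multivariate
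polynomials $f_0,\dots,f_T$ over $\F_2$, of total degree at most $\Delta$, with two
procedures that work over every finite field of characteristic two. The first evaluates
$f_0$. The second, the \emph{reduction}, takes $i\ge1$ and a point $z$, names two points
$z',z''$, and computes $f_i(z)$ from $f_{i-1}(z')$ and $f_{i-1}(z'')$. A \emph{claim} at
level $i$ is a pair $(z,v)$, and it is \emph{true} if $f_i(z)=v$. Standard arithmetization
turns the statement $x\in L$ into one claim at the top of a ladder with $T=O(RS)$ and
$\Delta=\poly(S)$ (Lemma~\ref{lem:ladder}).

\paragraph{The protocol.}
Let $\F$ be the field with $2^{N+1+\lceil\log\Delta\rceil}$ elements, and fix distinct
$\alpha_1,\dots,\alpha_{N^2}\in\F$. For a word $w$ of length at most $N$, let
$\langle w\rangle\in\F$ be the element whose binary representation is $1w$. Different
words, including words of different lengths, give different elements.

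The verifier keeps a list $\Pi_i$ of claims for each level $i$. At first $\Pi_T$ holds the
input claim and the other lists are empty. Nothing is ever deleted. Round $t=1,\dots,N$
has three steps.
\begin{enumerate}
\item \emph{Merge.} For each $i\ge1$ with $\Pi_i=((z_1,v_1),\dots,(z_p,v_p))$ nonempty, let
$\Gamma_{i,t}$ be the curve of degree less than $p$ with $\Gamma_{i,t}(\alpha_j)=z_j$. The
prover sends a univariate polynomial $h_{i,t}$ of degree at most $\Delta N^2$, supposedly
$f_i\circ\Gamma_{i,t}$. The verifier checks that $h_{i,t}(\alpha_j)=v_j$ for all $j$.
\item \emph{Read.} The verifier publishes $\omega_t$ and sets
$\zeta=\langle\omega_1\cdots\omega_t\rangle$.
\item \emph{Challenge.} For every curve $\Gamma_{i,u}$ defined so far, $u\le t$, put
$z=\Gamma_{i,u}(\zeta)$. The prover sends values $v',v''$, supposedly $f_{i-1}(z')$ and
$f_{i-1}(z'')$. The verifier checks that the reduction turns them into $h_{i,u}(\zeta)$,
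and appends $(z',v')$ and $(z'',v'')$ to $\Pi_{i-1}$. Claims entering $\Pi_0$ are checked
immediately by evaluating $f_0$.
\end{enumerate}
The verifier accepts if all checks pass. Round $t$ adds at most $2t$ claims to a list, so
$p\le N^2$ in every merge.

\paragraph{Why few tapes survive.}
Consider the lowest level that holds a false claim. This level never rises. The next
polynomial sent for it is wrong, and it agrees with the right one at no more than
$\Delta N^2$ points. As soon as the tape reaches a prefix outside this set, a false claim
appears one level lower. The tape has at most $\Delta N^2+2$ ways to leave the set or to
end inside it. An accepted tape is therefore specified by at most $T$ choices, each among
$\Delta N^2+2$ words of varying lengths.

The min-entropy needed is thus $O(T\log(N\Delta))$. The ordinary protocol for the same
ladder uses $\Theta(T\log(T\Delta))$ uniform coins. For $N=\poly(T)$, min-entropy replaces
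uniform coins at a constant exchange rate, however it is spread over the tape.

\section{Black-box simulation: a sharp entropy rate}\label{sec:blackbox}

Partial plays of a general game cannot be merged along a curve. A polynomial-time verifier
can follow only polynomially many of them, and this limits the sources it can tolerate.

\begin{theorem}[Simulation]\label{thm:upper}
Fix $a>0$, let $\log n\le g\le\poly(n)$, and put $s=2^{-a\log^2n/g}$. Games with $g$ rounds
and moves of $\poly(n)$ bits have a polynomial-time public-coin black-box verifier that has
perfect completeness and has soundness error at most $2^{-n}$ under every source of rate $s$.
\end{theorem}

For the lower bound, Merlin's moves have $n^2$ bits and Arthur's have
$\lceil\log(3n^2)\rceil$ bits.

\begin{theorem}[Matching lower bound]\label{thm:lower}
For every integer $c\ge1$ there is a constant $K$ such that the following holds for all large
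$n$ and $K\log n\le g\le n$. Suppose that a verifier of cost $n^c$, with a uniform tape of
length $N$ and a suitable prover, accepts each $g$-round game of value one with probability at
least $2/3$.
\begin{enumerate}[label=(\roman*)]
\item Put $s=2^{-K\log^2n/g}$. On some game of value at most $1/3$, some deterministic prover
is accepted on at least $2^{sN-1}$ tapes. It is therefore accepted with probability at least
$1/2$ under some source of rate $s$.
\item For each $s\in(0,1)$ there is $K'=K'(c,s)$ such that, if $g\ge K'\log^3n$, some game of
value at most $1/3$, some deterministic prover, and some source in $\Q_{s,1}$ give acceptance
probability at least $1/2$.
\end{enumerate}
\end{theorem}

Thus every constant in the exponent of $2^{-\Theta(\log^2n/g)}$ can be reached in some
polynomial time, and each polynomial reaches only a bounded constant. Part~(i) also limits
error reduction. Soundness error $2^{-k}$ under uniform coins forces $N-k\ge sN-1$, and hence
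\[
 N\ge\frac{(k-1)g}{K\log^2n}.
\]

\begin{corollary}[The relativized threshold]\label{cor:oracle}
Fix $s\in(0,1)$ and a polynomial-time computable $g=g(n)\le n$. The statement ``every language
with a $g$-round interactive proof has an interactive proof that tolerates rate $s$'' holds
relative to every oracle if and only if $g=O(\log^2n)$. Moreover, relative to some oracle, a
language in $\IP$ has no interactive proof that tolerates $\Q_{s',1}$ for any $s'<1$.
\end{corollary}

\paragraph{Why the threshold is $\log^2n$.}
The verifier may draw one challenge from a short interval of the tape and another from a long
one. The adversary must therefore attack all $\Theta(\log n)$ dyadic lengths. To preserve a
constant fraction of the entropy, it can fix only about a $1/\log n$ fraction of the intervals
of each length. A play with $g$ challenges avoids a random attack of this kind with probability
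about $\exp(-g/\log n)$. Polynomially many plays can make up for this exactly when
$g=O(\log^2n)$. Theorem~\ref{thm:upper} shows that no cleverer attack exists. The main work in
Theorem~\ref{thm:lower} is to show that an arbitrary verifier, which may request hashes or other
global information about Merlin's strategy, effectively follows only polynomially many plays.

\section{Conclusion and further questions}\label{sec:conclusion}

An interactive proof for $\PSPACE$ does not need any particular challenge to be random. It needs
only a tape that is hard to guess as a whole. For general games this fails beyond $\log^2n$ rounds.

Three questions remain. The black-box threshold for $\Q_{s,1}$ lies between $\log^2n$ and
$\log^3n$ rounds, and we have not located it more precisely. Our protocol has polynomial overhead
in $N$, and it would be useful to know whether constant rate allows constant overhead. Finally,
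proofs with two provers rely on secrecy as well as unpredictability. At which entropy rates do they
still capture $\mathsf{NEXP}$?

\appendix

\section{Detailed related work}\label{app:related}

The closest result is the simulation with block sources in \cite{DOPS}. The same paper shows that
zero knowledge and several other privacy tasks are impossible with imperfect randomness. Bishop and
Dodis \cite{BD} prove that $\IP=\PSPACE$ survives adversarial errors on the communication channel.
Their verifier has perfect coins.

The identity $\IP=\PSPACE$ is due to Lund, Fortnow, Karloff, and Nisan \cite{LFKN} and Shamir
\cite{Shamir}. Doubly efficient proofs for uniform $\mathsf{NC}$ are due to Goldwasser, Kalai, and
Rothblum \cite{GKR}. Lemma~\ref{lem:ladder} is their arithmetization, written as a downward
self-reducible sequence in the manner of Trevisan and Vadhan \cite{TV}. Passing a curve through many
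points is a standard device in probabilistically checkable proofs \cite{ALMSS} and in mergers
\cite{DW}. Xu \cite{Xu} uses prefixes of varying lengths to account for a correlated tape, and our
soundness proof adopts this viewpoint.

Running many plays of a game on the outputs of a sampler is the method of \cite{BGG}, and the
connection between samplers and extractors is Zuckerman's \cite{Z97}. The counting step in
Lemma~\ref{lem:schedules} is a finite dyadic form of the fact that mean porous sets have small
dimension \cite{KR}.

Aiello, Goldwasser, and H{\aa}stad \cite{AGH} separated numbers of rounds relative to an oracle. The
observer in Appendix~\ref{app:lower} performs a variant of the density-restoring decomposition used in
lifting theorems \cite{GPW} and in presampling \cite{Unruh,CDGS}. We combine it with random windows and
a second-moment comparison between planted and unplanted games.

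\section{Proofs for polynomial space}

\begin{lemma}[Soundness for ladders]\label{lem:sound}
In the protocol of Section~\ref{sec:pspace}, a true input claim is accepted on every tape when the
prover is honest. A false one is accepted with probability at most
$(\Delta N^2+2)^T\pg(\omega\mid Z)$.
\end{lemma}

\begin{proof}
The honest prover keeps all claims true and passes all checks. Suppose that the input claim is false,
and put $d=\Delta N^2$. The \emph{front} is the least $i$ such that $\Pi_i$ contains a false claim. It
starts at $T$, never increases, and is at least one as long as no check has failed.

We build a guesser that is given $Z$ but not $\omega$. It runs the prover against a copy of the
verifier, supplies the tape bits itself, and gives up if a check fails. It works in stages. A stage
begins when a word $w$ with $|w|<N$ has been supplied and $|w|$ rounds are complete. Let $i$ be the
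front and $u=|w|+1$. The guesser runs the merge step of round $u$. If the checks pass, then
\[
 e=h_{i,u}-f_i\circ\Gamma_{i,u}
\]
has degree at most $d$. It is nonzero, since it does not vanish at the $\alpha_j$ belonging to a false
claim.

Grow a binary tree of words from $w$. Expand $w$ itself, and expand any other word $w'$ in the tree
exactly when $|w'|<N$ and $e(\langle w'\rangle)=0$. The encoding is injective, so at most $d+1$ words are
expanded and there are at most $d+2$ leaves. Every tape extending $w$ passes through exactly one leaf.
The guesser picks a uniform leaf $w'$ and supplies its remaining bits, running the protocol through
round $|w'|$. If $|w'|=N$, it outputs $w'$.

Otherwise $e(\zeta)\ne0$ for $\zeta=\langle w'\rangle$. In round $|w'|$, the true values of $f_{i-1}$ would
make the reduction output $f_i(\Gamma_{i,u}(\zeta))\ne h_{i,u}(\zeta)$. Either a check fails or a false
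claim enters $\Pi_{i-1}$. Hence every stage but the last lowers the front, and an accepting simulation
has at most $T$ stages.

Fix an accepting transcript $\tau$, and let $y\in\{0,1\}^N$ be the tape published in it. To produce
$\tau$, the guesser must pick one specified leaf in each of at most $T$ stages. Conditioned on $\omega=y$,
the prover starts in the same state in the simulation as in the real interaction, and along $\tau$ it
receives the same messages. Therefore
\[
 \Pr\{\omega=y,\ \text{the simulation produces }\tau\}
 \ge(d+2)^{-T}\Pr\{\omega=y,\ \text{the real interaction produces }\tau\}.
\]
On the event on the left, the guesser outputs $\omega$. Summing over $\tau$ gives
$\pg(\omega\mid Z)\ge(d+2)^{-T}\Pr\{\text{accept}\}$.
\end{proof}

\begin{lemma}[Standard arithmetization]\label{lem:ladder}
For $L$ as in Theorem~\ref{thm:main} and each input $x$, there is a ladder with $T=O(RS)$,
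$\Delta=\poly(S)$, and $O(S)$ variables, and an explicit point $z_0$ such that $x\in L$ if and only if
$f_T(z_0)=1$. Its two procedures take $n\poly(S)$ field operations. Each $f_i$ can be evaluated with
$2^{O(S)}R$ field operations.
\end{lemma}

\begin{proof}
Encode configurations, including the input address, by $m=O(S)$ bits. We may assume that each
configuration has two ordered successors, and that a halting configuration is existential and has itself
as both successors. Consider the predicates ``$z$ is accepting,'' ``$z$ is existential with successors
$u,v$,'' and ``$z$ is universal with successors $u,v$.'' They have explicit formulas of size $\poly(S)$ in
$z,u,v$ and the input bit addressed by $z$. Replace conjunction by multiplication and negation by adding
one. Replace the input bit by the multilinear extension of $x$ in the address variables. This gives
polynomials $F_0,W_\exists,W_\forall$ of degree at most $\Delta_0=\poly(S)$, computable with $n\poly(S)$
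operations. For $1\le j\le R$, write $F=F_{j-1}$ and define
\begin{align*}
 \Phi_j(z,u,v)&=W_\forall(z,u,v)F(u)F(v)+W_\exists(z,u,v)\bigl(F(u)+F(v)+F(u)F(v)\bigr),\\
 F_j(z)&=\sum_{u,v\in\{0,1\}^m}\Phi_j(z,u,v).
\end{align*}
On a configuration $z$, the value $F_j(z)$ indicates acceptance within $j$ steps. Since $u,v$ are summed
out, $\deg F_j\le\Delta_0$ and $\deg\Phi_j\le3\Delta_0$.

List $F_0$ and then, for each $j$, the polynomial $\Phi_j$ followed by its $2m$ successive partial sums,
the last of which is $F_j$. Each entry after $F_0$ reduces to two values of the preceding one. Thus
$T=(2m+1)R$ and $\Delta=3\Delta_0$, and $z_0$ is the initial configuration. To evaluate an entry, tabulate
the $F_j$ on $\{0,1\}^m$ and expand the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:pspace}]
The two lemmas give parts (i) and (ii) of the theorem. The field can be constructed deterministically in
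time polynomial in its degree \cite{Shoup}. The protocol handles at most $TN$ curves and $O(TN^2)$ claims.
The honest prover finds each $h_{i,t}$ by interpolation from $\Delta N^2+1\le|\F|$ values. This proves (iii).

For $\PSPACE$, take $R$ and $S$ polynomial \cite{CKS}. For logspace-uniform $\mathsf{NC}$, take $R$
polylogarithmic and $S=O(\log n)$ \cite{Ruzzo}. In both cases $r=O(RS\log S)$ works. The guessing
probability is at most $2^{-k}$ under min-entropy $k$, at most $2^{\ell-N}$ for a uniform tape with $\ell$
leaked bits, and at most $D2^{-sN}$ over $\Q_{s,D}$. Substitution gives the corollary.
\end{proof}

\section{Proof of the black-box simulation}

Divide the tape into $M=2^J$ equal \emph{atoms}. A \emph{cell} is a dyadic interval of atoms, and $|X|$ is
the number of atoms in the cell $X$. A \emph{schedule} is a set of $g$ disjoint cells, taken in tape order.

\begin{lemma}[A small family of schedules]\label{lem:schedules}
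Let $a,g,s$ be as in Theorem~\ref{thm:upper}, and put $\alpha=s^2$. For some $M=\poly(n)$, there is an
explicit family of at most $M^2$ schedules with the following property. Whenever at least $\alpha M$ atoms
are marked, some schedule has a marked atom in each of its cells.
\end{lemma}

\begin{proof}
Let $b$ be the least power of two with $b\ge2g/\log n$, so that $2\le b<4g/\log n$. Put
\[
 u=\lceil\log n\rceil,\qquad J=\log b+u+\lceil3b\ln(1/\alpha)\rceil=O(\log n).
\]
A cell is \emph{empty} if it has no marked atom. A \emph{block} is a cell with at least $b$ atoms, and its
\emph{parts} are its $b$ equal subcells. A block is \emph{porous} if it is nonempty but has an empty part.
Let $k(X)$ count the porous blocks strictly containing $X$, and give $X$ the weight $|X|\theta^{k(X)}$,
where $\theta=1+1/(2b)$.

Start from the whole tape, which has weight $M$, and repeatedly halve every nonempty cell with more than one
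atom. The process ends with the marked atoms and the maximal empty cells. Halving a porous block adds a
$1/(2b)$ fraction of its weight to the total. Other halvings preserve the total.

Charge the increase at a porous block $B$ to a maximal empty cell $X\subset B$ with $|X|\ge|B|/b$. The blocks
charged to $X$ are ancestors of $X$, so their sizes sum to less than $2b|X|$, and each has $k(B)\le k(X)$. The
total charge to $X$ is therefore at most its own weight. It follows that the marked atoms have total weight
at most $M$. Some marked atom $x$ then has $\theta^{k(x)}\le1/\alpha$. Since $\ln\theta\ge1/(3b)$, this gives
$k(x)\le3b\ln(1/\alpha)$.

The atom $x$ lies in $J-\log b+1$ blocks, so at least $u$ of them have no empty part. From each of $u$ such
blocks, take the $b/2$ parts in the half that does not contain $x$. These $ub/2\ge g$ cells are disjoint and
nonempty. Keep the first $g$. The resulting schedule is determined by $x$ and a subset of $\{1,\dots,J\}$, and
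the family consists of all schedules of this form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let Arthur's moves have $\ell$ bits, and put $\varepsilon=1/(3g)$. For every $\kappa\le N$ there is a
polynomial-time extractor for $N$-bit sources of min-entropy $\kappa$, with error $\varepsilon$, seed length
$d=O(\log(N/\varepsilon))$, and $\kappa/2$ output bits \cite[Theorem~1.5]{GUV}. Take $\kappa=2(d+\ell)$ and
$W=2^d$, and view it as a map
\[
 \operatorname{Ext}:\{0,1\}^N\times[W]\to[W]\times A.
\]
For any $f:[W]\times A\to[0,1]$, fewer than $2^\kappa$ strings $z$ satisfy
$\E_y f(\operatorname{Ext}(z,y))>\E f+\varepsilon$. Otherwise the uniform law on those strings would violate the
extractor property.

For each schedule of Lemma~\ref{lem:schedules}, the verifier keeps a population of $W$ partial plays, initially
of length zero. It publishes the tape in order. Just before a cell of the schedule begins, the prover extends each
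of the $W$ plays by a move of Merlin. When the cell ends, let $z$ be its contents, padded with zeros to length $N$.
The new population has one play for each $y\in[W]$: if $\operatorname{Ext}(z,y)=(j,a')$, it is the old $j$th play
followed by $a'$. The verifier accepts if all final plays of all schedules are winning. Completeness is perfect.

Fix a game of value at most $1/3$ and, without loss of generality, a deterministic prover. Call a cell \emph{bad}
for a tape if, in some schedule, the average value of the population rises by more than $\varepsilon$ across that
cell. Merlin's moves cannot raise a value. Given the bits before a cell, at most $M^22^\kappa$ choices of its
contents therefore make it bad.

On an accepted tape every schedule contains a bad cell, because $1/3+g\varepsilon<1$. Mark the atoms that lie in no
bad cell. By Lemma~\ref{lem:schedules}, fewer than $\alpha M$ atoms are marked. We can describe the tape by naming
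its maximal bad cells, which are disjoint, and then proceeding from left to right. Marked atoms are written out.
Each maximal bad cell is given by its index among the bad contents. The number of accepted tapes is at most
\[
 2^{2M}\cdot2^{\alpha N}\cdot(M^22^\kappa)^M .
\]
Here $s-\alpha=s(1-s)\ge1/\poly(n)$, while $M$ does not depend on $N$ and $\kappa$ depends on it logarithmically.
Some multiple $N=\poly(n)$ of $M$ thus makes this number at most $2^{sN-n}$.
\end{proof}

If each of $g$ fixed intervals has min-entropy $\kappa+n$ given the past, one schedule already gives error
$g2^{-n}$. This is why block sources suffice relative to every oracle.

\section{Proofs for the black-box lower bound}\label{app:lower}

Put $C=n^c$, $h=c+1$, and $m=n^2$, so that $Y=\{0,1\}^m$ and $3n^2\le|A|<6n^2$. Asymptotic notation refers to
$n\to\infty$ with $c$ fixed, uniformly in $g$ and the verifier.

We first analyze an honest execution on a random game of value one. We then build around this execution a game of
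small value that gives the same answers to the verifier's queries. Finally we reverse the order, drawing the game
first and letting a cheating prover reproduce the execution.

\subsection{Two families of games}

A \emph{node} is a sequence of fewer than $g$ moves of Arthur, and $\mathcal V$ is the tree of nodes. A
\emph{strategy} is a map $\sigma:\mathcal V\to Y$. A \emph{position} is a partial play ending with a move of Merlin.
Let $e_\sigma(v)$ be the position reached when Arthur plays $v$ and Merlin follows $\sigma$. The game $G_\sigma$
consists of the plays that follow $\sigma$. It has value one.

A \emph{labeling} $\lambda$ assigns to each position either $\bot$ or a list in $A^n$. A play belongs to $G_\lambda$
if none of its positions is labeled $\bot$ and, in at least one round, Arthur's move is in the list of the position
just before it. Whatever Merlin does, this has probability at most $gn/|A|\le1/3$. Thus \emph{every} $G_\lambda$ has
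value at most $1/3$.

A \emph{null label} is $\bot$ with probability $1-2^{-n}$ and is otherwise a uniform list. Each list has probability
$\pi=2^{-n}|A|^{-n}$. Both $|\mathcal V|$ and $1/\pi$ are at most $2^{O(n\log n)}$.

\subsection{The ideal experiment}

For each $\sigma$, fix a deterministic prover $P_\sigma$ that is accepted on $G_\sigma$ with probability at least
$2/3$. Draw $\sigma$ and $\omega$ independently and uniformly. Let $P_\sigma$ interact with the verifier in the
presence of an \emph{observer}, who may ask yes-or-no questions about $\sigma$. The \emph{record} is the sequence of
all bits exchanged and all answers given to the observer. At any moment, $\Sigma$ is the set of strategies that would
produce the recorded prover bits and answers when given the recorded verifier bits.

The observer maintains a prefix-closed set $I$ of \emph{exposed} nodes, initially empty, on which all members of
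$\Sigma$ agree. An \emph{extension} is a nonempty set $F\subseteq\mathcal V\setminus I$ such that $I\cup F$ is
prefix-closed. After each prover bit, the observer restores the condition
\begin{equation}\label{eq:spread}
 \Pr_{\sigma\in\Sigma}\{\sigma|_F=y\}\le2^{-m|F|/2}
 \qquad\text{for every extension }F\text{ and every }y\in Y^F.
\end{equation}
As long as the condition fails, it takes the first violating pair and asks whether $\sigma|_F=y$. If so, it adds $F$ to
$I$. Each question enlarges $I$ or shrinks $\Sigma$, so this loop ends.

The verifier's queries are answered \emph{from the record}. A play is declared winning exactly when all its $g$ nodes
are currently exposed and it follows $\sigma$.

\begin{lemma}\label{lem:ideal}
In the ideal experiment:
\begin{enumerate}[label=(\alph*),nosep]
\item Given any initial part of the record, $\sigma$ and $\omega$ are independent, and $\sigma$ is uniform on $\Sigma$.
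\item Except with probability $C2^{-m/2}$, all queries are answered as in $G_\sigma$.
\item The event $\mathcal A$ that the verifier accepts and finally $|I|\le C$ has probability at least $2/3-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the preceding record, each entry is a function of $\sigma$ alone or of $\omega$ alone. The pairs
$(\sigma,\omega)$ consistent with a record therefore form a product set, which proves (a).

An answer is wrong only if the play follows $\sigma$ and has an unexposed node. Its first unexposed node is an extension
of size one. Condition \eqref{eq:spread} holds whenever the verifier acts. Given $\omega$ and the current record, a wrong
answer thus has probability at most $2^{-m/2}$. This proves (b), and it shows that the verifier accepts with probability
at least $2/3-o(1)$.

The \emph{surprisal} of an entry is minus the logarithm of its conditional probability. By (a), the surprisals of the
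prover bits and of the observer's answers sum to $\log(|Y^{\mathcal V}|/|\Sigma|)$, which is at least $m|I|$. A prover bit
has expected surprisal at most one. A question whose answer is yes with probability $p>2^{-m|F|/2}$ has expected surprisal
at most
\[
 p\log(1/p)+p\log e\le p|F|(m/2+2),
\]
and it increases $|I|$ by $p|F|$ in expectation. Summing gives $m\E|I|\le C+(m/2+2)\E|I|$. Hence $\E|I|=o(C)$, and
Markov's inequality proves (c).
\end{proof}

\subsection{Random windows and the planted law}

Number the rounds of the interaction $1,\dots,C$. A \emph{window} is an interval $(k2^j,(k+2)2^j]$, where $k\ge0$ and
$0\le j\le\lceil\log C\rceil$ are integers. Independently of the ideal experiment, select each window independently with
probability
\[
 \rho=\frac{6h(2c+1)\ln n}{g}.
\]
For $K$ large, $\rho\le1/2$. Let $U$ be the set of rounds that lie in a selected window. These are the rounds in which
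the cheating prover will predict the verifier's bit. A round lies in at most two windows of each length. For $K$ large,
every round $i$ therefore satisfies
\begin{equation}\label{eq:s0}
 \Pr\{i\notin U\}\ge s_0:=(1-\rho)^{2(\lceil\log C\rceil+1)}\ge2^{-K\log^2n/g}.
\end{equation}

The verifier bits of the rounds outside $U$ separate the rest of the record into at most $C+1$ \emph{phases}. Condition
\eqref{eq:spread} holds at the start of each phase. Let $J$ be the set of nodes exposed in a phase. For $v\in J$, let $L(v)$
list the $n$ moves $a$ for which $va$ has the most descendants in $J$. A node counts as its own descendant, and ties are
broken in a fixed order.

The \emph{planted law} $\Pl$ of $(U,\lambda,H,\omega)$ is defined as follows. Draw $U$, and run the ideal experiment to
obtain the full record $H$ and the tape $\omega$. Put $\lambda(e_\sigma(v))=L(v)$ for every exposed $v$. These positions and
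lists are determined by $U$ and $H$. Give all other positions independent null labels. Call the outcome \emph{good} if
$\mathcal A$ holds and every query was answered as in $G_\lambda$.

\begin{lemma}\label{lem:planted}
$\Pl\{\mathcal A\text{ holds but the outcome is not good}\}=o(1/C)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ideal}(b), we may fix an outcome of the ideal experiment in $\mathcal A$ whose answers all agree with
$G_\sigma$. A play declared losing does not follow $\sigma$, so its last position receives a null label. Except with
probability $C2^{-n}$, all these labels are $\bot$, and the plays are losing in $G_\lambda$.

A play declared winning has a list at each of its positions. Call a step $v\to va$ \emph{listed} if $a$ appears in $L(v)$.
It remains to show that the path to each exposed node of depth $g-1$ has a listed step.

First, any $h$ consecutive nodes of a path that are exposed in one phase contain a listed step. Indeed, at an unlisted step
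$v\to va$, the node $v$ has at least $n+1$ times as many descendants in $J$ as $va$ has. If all $h-1$ steps were unlisted, we
would get $|J|\ge(n+1)^c>C$.

Now take $\lfloor g/h\rfloor\ge g/(2h)$ disjoint groups of $h$ consecutive nodes on the path. Suppose that the first and last
nodes of a group are exposed in rounds $t\le t'$. If $t=t'$, the group lies in one phase and we are done. Otherwise let $2^j$
be the least power of two with $2^j\ge t'-t$. Assign to the group the window with this $j$ and $k=\lfloor t/2^j\rfloor$. This
window contains $(t,t']$ and has length less than $4(t'-t)$. If it is selected, the group lies in one phase.

Exposure times do not decrease along the path, so the intervals $(t,t']$ of different groups are disjoint. Each window is thus
assigned to at most three groups. The probability that no assigned window is selected is at most
\[
 \exp\bigl(-\rho g/(6h)\bigr)=n^{-2c-1}.
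\]
There are at most $C$ paths, so the union bound contributes $1/(nC)$.
\end{proof}

\subsection{Drawing the game first}

Fix $U$ and a record $H_0$ that ends at the start of a phase. Let $p(o)$ be the ideal conditional probability that this phase
has outcome $o$, and let $J(o)$ be the set of nodes it exposes. For a labeling $\lambda$, put
\[
 \Lambda_o(\lambda)=\prod_{v\in J(o)}\frac{\1\{\lambda(e_\sigma(v))=L(v)\}}{\pi},
 \qquad \bar\Lambda(\lambda)=\sum_op(o)\Lambda_o(\lambda).
\]
The positions and lists in the product are determined by $H_0$ and $o$.

The \emph{online law} $\On$ first draws $U$ and a labeling $\lambda$ with independent null labels. It then generates the record
from left to right. A verifier bit in a round outside $U$ is drawn from its ideal conditional law. A phase is drawn all at once,
with probabilities $p(o)\Lambda_o(\lambda)/\bar\Lambda(\lambda)$, or with probabilities $p(o)$ if $\bar\Lambda(\lambda)=0$.
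Finally, $\omega$ is drawn from its ideal conditional law given the full record.

\begin{lemma}\label{lem:online}
The total variation distance between $\Pl$ and $\On$ is at most $2^{-\Omega(n^2)}$.
\end{lemma}

\begin{proof}
Fix $U$ and $H_0$, and take the labels not planted in earlier phases to be null. Then $\E\Lambda_o=1$ for each $o$, so
$\E\bar\Lambda=1$. Draw $o,o'$ independently from $p$, using independent strategies $\sigma,\sigma'$ uniform on $\Sigma$. Let $F$
be the set of $v\in J(o)\cap J(o')$ with $e_\sigma(v)=e_{\sigma'}(v)$. Then $\E_\lambda[\Lambda_o\Lambda_{o'}]\le\pi^{-|F|}$.

A position determines all earlier positions of its play, so $F$ is empty or an extension. Also, $\sigma$ and $\sigma'$ agree on
$F$. By \eqref{eq:spread}, $F$ equals a given extension $F_0$ with probability at most $2^{-m|F_0|/2}$. Consequently
\[
 \E\bar\Lambda^2\le\sum_{F_0\subseteq\mathcal V}\bigl(2^{-m/2}/\pi\bigr)^{|F_0|}
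 =\bigl(1+2^{-m/2}/\pi\bigr)^{|\mathcal V|}=1+2^{-\Omega(n^2)},
\]
and so $\E|\bar\Lambda-1|\le2^{-\Omega(n^2)}$.

For fixed $U$, define hybrid $j$ as follows. Generate the record ideally through phase $j$, plant the lists of these phases, draw
the other labels as null, and continue by the online rule. Hybrid zero is $\On$ and the last hybrid is $\Pl$.

Hybrids $j$ and $j+1$ give the same law to the record $H_0$ preceding phase $j+1$. Condition on it. Relative to null labels on the
positions not yet planted, the pair $(\lambda,o)$ has density $p(o)\Lambda_o(\lambda)$ in hybrid $j+1$. In hybrid $j$ it has density
$p(o)\Lambda_o(\lambda)/\bar\Lambda(\lambda)$, or $p(o)$ where $\bar\Lambda(\lambda)=0$. The $L^1$ distance between these densities is
$\E|\bar\Lambda-1|$. Both hybrids continue by the same rule. Summing over at most $C+1$ phases proves the lemma.
\end{proof}

\subsection{The cheating prover and its source}

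\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Realize $\On$ by first drawing a \emph{seed} $\xi$. It consists of $U$, $\lambda$, and an independently drawn phase for every record
at which a phase could start. The seed defines a deterministic prover. At the start of each phase, this prover looks up the phase
drawn for its current record and sends the prover bits specified there. If the verifier's bits depart from that phase, or lead to a
record of ideal probability zero, it continues arbitrarily. Let $\Acc(\xi)$ be the set of tapes on which this prover is accepted when
queries are answered by $G_\lambda$.

On a good outcome of $\On$, the real interaction with tape $\omega$ follows $H$, by induction over the messages and queries. Thus
\begin{equation}\label{eq:good}
 \text{good}\ \Longrightarrow\ \omega\in\Acc(\xi),
 \qquad\text{and}\qquad \On\{\text{good}\}\ge2/3-o(1),
\end{equation}
where the second statement follows from Lemmas~\ref{lem:ideal}--\ref{lem:online}.

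Let $p_i$ be the ideal probability of the verifier's $i$th bit given the preceding record. For $w=\omega_1\cdots\omega_t$, let $p_i^w$ be
the same probability given also that the tape starts with $w$. Put
\[
 \iota_t=\sum_{i\in U}\ln\frac{p_i^w}{p_i}.
\]
By Bayes' rule and Lemma~\ref{lem:ideal}(a), the ideal probability of the prefix $w$ given $H$ is
\begin{equation}\label{eq:bayes}
 2^{-t}\prod_{i=1}^C\frac{p_i^w}{p_i}.
\end{equation}
Given $\xi$, the record is determined by the verifier bits outside $U$, and it has probability $\prod_{i\notin U}p_i$. Its joint probability
with the prefix $w$ is therefore $2^{-t}e^{\iota_t}\prod_{i\notin U}p_i^w$. The products $\prod_{i\notin U}p_i^w$ are probabilities of distinct
branches of a decision tree, so they sum to at most one over the records compatible with $\xi$ and $w$. Hence, for every word $w$ of length $t$,
\begin{equation}\label{eq:change}
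 \E_\On\bigl[e^{-\iota_t}\1\{\omega\text{ starts with }w\}\bigm|\xi\bigr]\le2^{-t}.
\end{equation}

\emph{Part (i).}
For $t=N$, every $p_i^w$ equals one. Put
\[
 X=N-\frac{\iota_N}{\ln2}=N-\sum_{i\in U}\log\frac1{p_i}.
\]
By \eqref{eq:bayes}, $\sum_i\log(1/p_i)\le N$, so $0\le X\le N$. Under $\Pl$, the set $U$ is independent of $(H,\omega)$, and \eqref{eq:s0} gives
$\E_\Pl[X\mid H,\omega]\ge s_0N$. Since $\mathcal A$ is determined by $(H,\omega)$, we have $\E_\Pl[(X-s_0N)\1_{\mathcal A}]\ge0$. As
$|X-s_0N|\le C$, Lemmas~\ref{lem:planted} and~\ref{lem:online} give
\[
 \E_\On[(X-s_0N)\1_{\rm good}]\ge-o(1).
\]
Sum \eqref{eq:change} over $w\in\Acc(\xi)$, and apply \eqref{eq:good} and Jensen's inequality:
\[
 \E|\Acc(\xi)|\ge\E_\On[2^X\1_{\rm good}]\ge(2/3-o(1))\,2^{s_0N-o(1)}\ge2^{sN-1}.
\]
Fix a seed that attains this bound. Give each accepted tape probability $\min\{2^{-sN},1/|\Acc(\xi)|\}$, and spread any remaining mass evenly over
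the other tapes. This source has rate $s$ and gives acceptance probability at least $1/2$.

\emph{Part (ii).}
Put $q=1-s_0\le K\log^2n/g$. In the ideal experiment, each term $\ln(p_i^w/p_i)$ has nonnegative expectation, since that expectation is an average of
relative entropies. By \eqref{eq:bayes}, the terms sum to at most $t\ln2$. Independence of $U$ then gives $\E_\Pl\iota_t\le qt$.

Given $U$, $w$, and the preceding record, each ratio $p_i/p_i^w$ has mean at most one. Hence $\E_\Pl e^{-\iota_t}\le1$. The function
$\varphi(x)=x+e^{-x}-1$ is nonnegative, convex, zero at zero, and increasing for $x\ge0$. We have shown that $\E_\Pl\varphi(\iota_t)\le qt$. With
$\theta=(1-s)/2$, Markov's inequality gives, for $t\ge1$,
\[
 \Pl\{\iota_t>\theta t\ln2\}\le\frac{qt}{\varphi(\theta t\ln2)}\le\frac{q}{\varphi(\theta\ln2)}.
\]
Let $\mathcal T$ be the set of integers $\lceil(1+\theta)^j\rceil\le N$, $j\ge0$. It has $O_{c,s}(\log n)$ elements. If $g\ge K'\log^3n$ with $K'$ large,
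the sum of these bounds over $t\in\mathcal T$ is at most $1/10$. By Lemma~\ref{lem:online} and \eqref{eq:good}, there is a seed $\xi$ for which the event
\[
 \{\text{good, and }\iota_t\le\theta t\ln2\text{ for all }t\in\mathcal T\}
\]
has conditional probability at least $1/2$ under $\On$.

Let $\mu$ be the conditional law of $\omega$ given $\xi$, restricted to this event without renormalizing. It is supported on $\Acc(\xi)$ and has mass at
least $1/2$. By \eqref{eq:change}, $\mu[w]\le2^{-(1-\theta)|w|}$ when $|w|\in\mathcal T$. Every nonempty word $w$ has a prefix whose length is in $\mathcal T$
and is at least $|w|/(1+\theta)$. Since $(1-\theta)/(1+\theta)\ge s$, it follows that $\mu[w]\le2^{-s|w|}$ for all $w$. Every cover $\mathcal B$ of $\Acc(\xi)$
therefore has $\sum_{w\in\mathcal B}2^{-s|w|}\ge1/2$, and \eqref{eq:capacity} supplies the source.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
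Relative to any oracle, a $g$-round interactive proof can be made public-coin and perfectly complete with $O(g)$ rounds \cite{GS,FGMSZ}. If $g=O(\log^2n)$, pad
it to $\Theta(\log^2n)$ rounds and apply Theorem~\ref{thm:upper} with a sufficiently large $a$.

Otherwise, for every $K$ there are infinitely many $n$ with $g\ge K\log n$ and $2^{-K\log^2n/g}\ge s$. Let the oracle encode one $g(n)$-round game $G_n$ for each
$n$, of value one or at most $1/3$. The language $\{1^n:G_n\text{ has value one}\}$ then has a $g$-round proof.

Enumerate the polynomial-time oracle verifiers. For each in turn, choose such an $n$, for the constant $K$ belonging to its running time, so large that $G_n$ is still
undefined. Declare empty all other undefined games that the verifier could query on input $1^n$. It is now a black-box verifier for $G_n$ of polynomial cost. Either it
fails completeness on some game of value one with the uniform tape, or Theorem~\ref{thm:lower}(i) gives a game on which it fails soundness at rate $s$. Take that game as
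$G_n$. Games never defined are empty.

For the last assertion, take $g=n$, enumerate pairs consisting of a verifier and a rational $s'\in(0,1)$, and use Theorem~\ref{thm:lower}(ii). Rational values suffice because
$\Q_{s',1}$ shrinks as $s'$ grows.
\end{proof}

\end{document}
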